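\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{defi}{Definition}[section]
\newtheorem{tw}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{re}[defi]{Remark}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace*{\fill}$\blacksquare$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hb}{\hat\beta}

\title{From von Neumann Bialgebras to Quantum Groups.}
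\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract\hspace{1em}}{\small It is shown that the existence of Haar weights can be removed from the definition of a locally compact quantum group and proved as a theorem. A von Neumann algebra with a comultiplication has left and right Haar weights if and only if its translations are ergodic and two involutions defined by the comultiplication are closable. No multiplicative unitary, unitary antipode, scaling group or density condition is assumed.}

\setcounter{section}{-1}
\section{Introduction}

A locally compact group is defined without any mention of a measure, and the Haar measure is then a theorem. For quantum groups the same has been achieved in special cases, above all for compact ones by Woronowicz \cite{W1} and for discrete ones by Van Daele \cite{VD1}. The general definitions, from Kac algebras \cite{ES} to those of Kustermans and Vaes \cite{KV1,KV2} and of Masuda, Nakagami and Woronowicz \cite{MNW}, postulate Haar weights. The approach of Baaj and Skandalis \cite{BS} and of Woronowicz \cite{W2} postulates instead a multiplicative unitary, that is, the regular representation. There is then a trace formula for an invariant weight \cite{VD2,W3}, but it may give a weight which is not semifinite.

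So for every new family of examples the weights have been found by a separate argument. Stachura \cite{St} did this for double Lie groups, using the geometry of groupoids, and he regarded the general theory as conceptually incomplete; see \cite{DJM} for a recent construction. The problem of finding natural axioms which {\em imply} the existence of Haar weights is raised in \cite{V2,VD2}. Van Daele calls it perhaps the most interesting and challenging of the problems in his survey \cite{VD4}.

This paper solves the problem in the von Neumann algebraic setting. Let $M$ be an arbitrary von Neumann algebra and $\Delta$ a comultiplication on it. We prove (Theorem \ref{main}) that $(M,\Delta)$ {\em is a locally compact quantum group in the sense of Kustermans and Vaes if and only if the following two conditions hold.}
\begin{itemize}
\item[(E)] If $\Delta(x)=x\ot1$ or $\Delta(x)=1\ot x$, then $x$ is a scalar.
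\item[(R)] The antilinear maps
$$\Delta(x^*)(1\ot y)\mapsto\Delta(y^*)(1\ot x),\qquad \Delta(x^*)(y\ot1)\mapsto\Delta(y^*)(x\ot1)$$
are well defined and closable.
\end{itemize}
Closability refers to pointwise convergence on simple tensors of $L^2(M)\ot L^2(M)$. Both conditions involve nothing but $M$ and $\Delta$. We do not assume that the maps in (R) are densely defined, that there is any non-trivial unitary corepresentation, or that $M$ satisfies a countability condition.

The conditions have a plain classical meaning. For a finite semigroup $G$, condition (R) says that every step $h\to gh$ can be undone by another left multiplication, and the same on the right. Together with (E) this gives $Gh=G=hG$ for all $h$, the familiar characterization of groups among semigroups. For commutative $M$ our theorem contains Mackey's step in the Weil--Mackey theorem \cite{We,Mac}: a standard Borel group with a quasi-invariant measure has an invariant one.

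The proof follows the plan of the classical argument, in which the Radon--Nikodym cocycle of a quasi-invariant measure is shown to be a coboundary. For quantum groups such cocycles were defined by Yamanouchi \cite{Y} and studied by Baaj and Vaes \cite{BV}, but their definition uses Haar weights. We obtain them in another way. From (R) we construct two operator valued weights with values in $M$, one for left and one for right translations. On a group the first one integrates $f(g,g^{-1}h)$ over $g$. Each of them attaches a Connes cocycle to any weight on $M$. The central step is to prove that the two operator valued weights commute. From this and (E) we get an operator playing the role of the scaling group, and after dividing by it we have a left and a right Radon--Nikodym cocycle. Slices of their quotient exhibit the left one as a coboundary, and this produces the Haar weight.

Several ingredients have known models. The first map in (R), with the same topology, is used by Van Daele \cite[Definition 2.2]{VD3} to describe the antipode, following \cite{KV1,VV}. There, Haar weights are needed to show that the antipode is well defined; our theorem is a converse. The operator $F$ of section 2 has the form of the Tomita operator of a dual weight, as computed by Vaes \cite[Lemma 3.11]{V1}. The formula of Proposition \ref{ovw} a) resembles the one for the operator valued weight of a basic construction \cite[Theorem 10.7]{EN}. The idea of finding an integral as an invariant element of a module goes back to Larson and Sweedler \cite{LS}.

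The result belongs to non-commutative measure theory: the algebra $M$, which plays the role of a measure class, is given. We do not construct it from $C^*$-algebraic data, as Haar did from the topology of a group.

The paper is organized as follows. Section 1 recalls what we need from modular theory. In section 2 we associate an operator valued weight with a closed involution of a bimodule. In section 3 we state the theorem and construct such involutions from (E) and (R). Section 4 proves the commutation, section 5 produces the Radon--Nikodym cocycles, and section 6 the Haar weights. In section 7 we prove the necessity of the conditions and sum up. Two appendixes treat measurable semigroups and multiplicative unitaries.

\section{Weights, modules and operator valued weights.}

Here we fix notation and list the standard results which will be used. References are \cite[Chapters VIII, IX]{T}, \cite{C} and \cite{H}. The symbol $\ot$ denotes the tensor product of Hilbert spaces or of von Neumann algebras. Representations and homomorphisms are normal and unital. Scalar products are linear in the second variable, $\omega_{\eta,\zeta}:=(\eta|\cdot\zeta)$, $\omega_\eta:=\omega_{\eta,\eta}$ and $p_\eta:=|\eta)(\eta|$. For a positive, non-singular, self-adjoint $Q$, the weight $\Tr_Q$ is given by $\Tr_Q(p_\eta)=\|Q^{1/2}\eta\|^2$. Such expressions are $+\infty$ outside the domain.

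\head{Modular theory.}

We fix a von Neumann algebra $M$ and an {\em arbitrary} normal, semifinite, faithful (n.s.f.) weight $\theta$ on it. The algebra acts on the GNS space $L$, and $\Lambda,\nabla,J,\sigma_t$ have their usual meaning. Let $\cT$ be the set of entire analytic $x\in M$ with $\sigma_z(x)\in\mathfrak n_\theta\cap\mathfrak n_\theta^*$ for all $z$. It is a $*$-ideal in the algebra of entire elements, it is $\sigma$-weakly dense in $M$, and $\Lambda(\cT)$ is dense in $L$. The entire elements of $M'$ are $\rho(x):=J\sigma_{i/2}(x)^*J$ with $x$ entire, and
\begin{equation}\label{rho}
\Lambda(yx)=\rho(x)\Lambda(y),\qquad \rho(x^*)^*=\rho(\sigma_{-i}(x)),\qquad \nabla^{it}\rho(x)\nabla^{-it}=\rho(\sigma_t(x)).
\end{equation}
If $\chi$ is any n.s.f. weight and $c$ is entire for $\sigma^\chi$, then
\begin{equation}\label{kms}
\chi(c^*zc)\le\|\sigma^\chi_{i/2}(c)\|^2\chi(z)\quad(z\ge0),\qquad
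\chi(cz)=\chi(z\sigma^\chi_{-i}(c))\quad(z\in\mathfrak m_\chi).
\end{equation}
The Connes cocycle is written $[\chi_1:\chi]_t$. The map $\chi_1\mapsto[\chi_1:\chi]$ is a bijection from n.s.f. weights onto strongly continuous unitary $\sigma^\chi$-cocycles. The following lemma is well known.

\begin{lem}\label{gen}
Let $\gamma$ be a continuous one parameter automorphism group of a von Neumann algebra acting on a Hilbert space, and let $A$ be a positive, non-singular, self-adjoint operator on this space. If $\gamma_{-i}(x)A\subset Ax$ for every entire $x$, then $\gamma_t(x)=A^{it}xA^{-it}$ for all $x$ and $t$.
\end{lem}
\pf Let $x$ be entire and let $\eta,\zeta$ have compact spectral support for $\log A$. The entire function $g(z):=(A^{i\bar z}\eta|\gamma_z(x)A^{iz}\zeta)$ is bounded on horizontal strips, and $g(z-i)=g(z)$. So it is constant.\qed

\head{Quadratic forms.}

Elements of the extended positive part of a von Neumann algebra are regarded as lower semicontinuous quadratic forms with values in $[0,\infty]$. Lower semicontinuity gives the following rule.
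\begin{itemize}
\item[(F)] If $m$ and $n$ agree on a form core of $n$, then $m\le n$. If moreover $n$ is bounded, then $m=n$.
\end{itemize}
If the core is an algebraic tensor product of two subspaces, then by polarization it is enough to compare $m$ and $n$ on simple tensors.

\head{Modules.}

For a Hilbert space $H$ put $\cB:=B(H)\ot M$. Let $\cE=H\ot M$ be the space of bounded operators $u:L\to H\ot L$ intertwining the actions of $M'$. It is a $\cB$-$M$-bimodule, in which the operators $\eta\ot y$ are $\sigma$-weakly total, and $u^*v\in M$, $uv^*\in\cB$ for $u,v\in\cE$. After choosing a unit vector $\eta_0\in H$ we may identify $\cE$ with $\cB(p_{\eta_0}\ot1)$. In particular, every $\sigma$-weakly closed right $M$-submodule of $\cE$ is $q\cE$ for a projection $q\in\cB$. For a finite sum $w=\sum u_jy_j$ with $u_j\in\cE$, $y_j\in\cT$ we put $\Lambda(w):=\sum u_j\Lambda(y_j)$, so that $\|\Lambda(w)\|^2=\theta(w^*w)$.

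An n.s.f. weight $\chi$ on $\cB$ has a spatial derivative $\nabla_\chi$ with respect to the weight $\theta(J\cdot J)$ on $\cB'=1\ot M'$ \cite{C}. The group $\nabla_\chi^{it}$ implements $\sigma^\chi$, and for $w$ as above
\begin{equation}\label{spatial}
\nabla_\chi^{it}=[\chi:\Tr\ot\theta]_t\,(1\ot\nabla^{it}),\qquad \chi(ww^*)=\|\nabla_\chi^{1/2}\Lambda(w)\|^2 .
\end{equation}
Every positive, non-singular, self-adjoint $A$ with $A^{it}(1\ot\nabla^{-it})\in\cB$ for all $t$ equals $\nabla_\chi$ for a unique $\chi$.

\head{Operator valued weights.}

Let $\alpha:M\to\cB$ be an injective homomorphism. By an {\em operator valued weight over} $\alpha$ we mean an n.s.f. operator valued weight from $\cB$ to $\alpha(M)$, followed by $\alpha^{-1}$. So $T(\alpha(x)^*b\,\alpha(x))=x^*T(b)x$. We use these results of Haagerup \cite{H}.
\begin{itemize}
\item An n.s.f. weight $\chi$ on $\cB$ has the form $\theta T$ iff $\sigma^\chi_t\alpha=\alpha\sigma_t$ for all $t$. Then $T$ is unique.
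\item $[\theta_1T:\theta_2T]_t=\alpha([\theta_1:\theta_2]_t)$ for n.s.f. weights $\theta_1,\theta_2$ on $M$.
\item For any Hilbert space $H_0$ there is an operator valued weight $T\ot\id$ on $\cB\ot B(H_0)$, determined by $(\theta\ot\Tr)(T\ot\id)=\theta T\ot\Tr$. It commutes with slices by elements of $B(H_0)_*^+$, and this construction respects compositions.
\end{itemize}
We call $E_t:=[\theta T:\Tr\ot\theta]_t$ {\em the cocycle of} $T$. It satisfies
\begin{equation}\label{cov}
\alpha(\sigma_t(x))=E_t\,(\id\ot\sigma_t)(\alpha(x))\,E_t^*.
\end{equation}
If $T_1$ is another operator valued weight, over $\alpha_1$ and with cocycle $E^1_t$, then by the chain rule
\begin{equation}\label{chain}
T(\id\ot T_1)\ \mbox{ has the cocycle }\ (\id\ot\alpha_1)(E_t)\,(1\ot E^1_t).
\end{equation}

\section{Operator valued weight of a closed involution.}

This section is technical and does not involve a comultiplication. Let $\alpha:M\to\cB=B(H)\ot M$ be a homomorphism.

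\begin{defi}{\em
An {\em $\alpha$-relation} is a $\sigma$-weakly closed real subspace $\cG\subset\cE\oplus\cE$ which together with $(u,v)$ contains $(v,u)$ and $(\alpha(x^*)uy,\alpha(y^*)vx)$ for all $x,y\in M$. Its {\em domain} $\cD$ is its image under the first projection, and its {\em null part} is $\cN:=\{v:(0,v)\in\cG\}$. We call $\cG$ an {\em involution} if $\cN=0$ and $\cD$ is $\sigma$-weakly dense in $\cE$. In this case we write $v=u^\sharp$ for $(u,v)\in\cG$.}
\end{defi}
For a Hilbert space $H_0$ let $\cG\ot B(H_0)$ be the $\sigma$-weakly closed real span of the pairs $(u\ot b,v\ot b^*)$, where $(u,v)\in\cG$ and $b\in B(H_0)$. By separate continuity of products it is an $(\alpha\ot\id)$-relation.

\begin{prop}\label{ovw}
Let $\alpha$ be injective and let $\cG$ be an involution. There is an operator valued weight $T$ over $\alpha$, with cocycle $E_t$, such that:
\begin{itemize}
\item[a)] $\cD=\{u\in\cE:T(uu^*)\mbox{ is bounded}\}$, and $T(u_1u_2^*)=(u_1^\sharp)^*u_2^\sharp$ for $u_1,u_2\in\cD$;
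\item[b)] $\cD$ is invariant under the maps $\kappa_t(u):=E_t(\id\ot\sigma_t)(u)$;
\item[c)] $(T\ot\id)(u_1u_2^*)=v_1^*v_2$ for $(u_1,v_1),(u_2,v_2)\in\cG\ot B(H_0)$.
\end{itemize}
\end{prop}
Let $\cD_0$ be the linear span of $\alpha(\cT)\cD\cT$, and let $G\subset(H\ot L)\oplus(H\ot L)$ be the norm closure of $\{(\Lambda(w),\Lambda(w^\sharp)):w\in\cD_0\}$. We first show that $G$ determines $\cG$.

\begin{lem}\label{back}
Let $u,v\in\cE$. If $(\alpha(x^*)u\Lambda(y),\alpha(y^*)v\Lambda(x))\in G$ for all $x,y\in\cT$, then $(u,v)\in\cG$.
\end{lem}
\pf Let $\ell$ be a $\sigma$-weakly continuous real functional on $\cE\oplus\cE$ vanishing on $\cG$. We have to show $\ell(u,v)=0$. There is $\omega\in M_*^+$ with
$$|\ell(w_1,w_2)|\le\omega(w_1^*w_1)^{1/2}+\omega(w_2^*w_2)^{1/2}.$$
Let $Y$ be the set of $a\in M$ such that $\omega(a^*\cdot a)\le C\theta$ for some constant $C$. This set is $\sigma$-weakly dense. Indeed, choose an n.s.f. weight $\theta_1\ge\omega$. By (\ref{kms}), $Y$ contains every $a$ for which $a\ot e_{12}$ is entire for the balanced weight $\theta\oplus\theta_1$ on $M\ot M_2(\mathbb C)$.

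For $a,b\in Y$ the functional
$$(\Lambda(w_1),\Lambda(w_2))\mapsto\ell(\alpha(a^*)w_1b,\alpha(b^*)w_2a),\qquad w_1,w_2\in{\rm span}\,\cE\cT,$$
is norm continuous. It vanishes when $w_1\in\cD_0$ and $w_2=w_1^\sharp$, so its continuous extension vanishes on $G$. Therefore $\ell(\alpha(a^*x^*)uyb,\alpha(b^*y^*)vxa)=0$ for $a,b\in Y$ and $x,y\in\cT$. This expression is separately $\sigma$-weakly continuous in $a,b,x,y$, so we may replace each of them by $1$.\qed

\noindent{\em Proof of Proposition \ref{ovw}: } We write $\rho(x)$ for $1\ot\rho(x)$. The space $G$ is invariant under the flip, and for entire $x$ it is invariant under $\alpha(x)\oplus\rho(x^*)$. So the projection $q$ onto $\{\zeta:(0,\zeta)\in G\}$ belongs to $\cB$ and commutes with $\alpha(M)$. By the lemma, $(0,qv)\in\cG$ for every $v\in\cE$, hence $q=0$. Thus $G$ is the graph of a closed, densely defined, antilinear operator $F=F^{-1}$. For entire $x$,
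$$\rho(x^*)F\subset F\alpha(x),\qquad \alpha(x^*)F\subset F\rho(x).$$
Taking adjoints and using (\ref{rho}) we get $\alpha(\sigma_{-i}(x))F^*\subset F^*\rho(x^*)$ and $\rho(\sigma_{-i}(x))F^*\subset F^*\alpha(x^*)$. So $A:=F^*F$ satisfies
$$\alpha(\sigma_{-i}(x))A\subset A\alpha(x),\qquad \rho(\sigma_{-i}(x))A\subset A\rho(x).$$
We apply Lemma \ref{gen} to both inclusions. The second shows that $A^{it}(1\ot\nabla^{-it})\in\cB$, so $A=\nabla_\chi$ for some $\chi$. The first shows that $\sigma_t^\chi\alpha=\alpha\sigma_t$, so $\chi=\theta T$ for an operator valued weight $T$ over $\alpha$. By (\ref{spatial}), for $u\in\cE$ and $x,y\in\cT$,
\begin{equation}\label{TF}
\theta(x^*T(uyy^*u^*)x)=\|F(\alpha(x^*)u\Lambda(y))\|^2 .
\end{equation}

a) For $u\in\cD$ the right hand side of (\ref{TF}) is $\|\alpha(y^*)u^\sharp\Lambda(x)\|^2$. By (F) we get $T(uyy^*u^*)=(u^\sharp)^*\alpha(yy^*)u^\sharp$. Let $y\to1$ $\sigma$-strongly$^*$ in the unit ball of $\cT$. Since $T(uyy^*u^*)\le T(uu^*)$ and $T$ is lower semicontinuous, $T(uu^*)=(u^\sharp)^*u^\sharp$. Polarization gives the formula in a).

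Conversely, let $\|T(uu^*)\|\le C^2$, and take $y$ in the unit ball of $\cT$. By (\ref{TF}) the formula $v_y\Lambda(x):=F(\alpha(x^*)u\Lambda(y))$ defines an operator of norm at most $C$. It intertwines the operators $\rho(a)$, so $v_y\in\cE$. For $x,z\in\cT$,
$$F(\alpha(x^*)uy\Lambda(z))=F(\rho(z)\alpha(x^*)u\Lambda(y))=\alpha(z^*)v_y\Lambda(x).$$
By the lemma $(uy,v_y)\in\cG$. Letting $y\to1$ and taking a $\sigma$-weak cluster point of $v_y$, we get $u\in\cD$.

b) Since $F=F^{-1}$, the unitaries $A^{it}$ commute with $F$. Moreover
$$A^{it}\alpha(x^*)u\Lambda(y)=\alpha(\sigma_t(x)^*)\kappa_t(u)\Lambda(\sigma_t(y)).$$
So for $u\in\cD$ the lemma gives $(\kappa_t(u),\kappa_t(u^\sharp))\in\cG$.

c) By a) the formula holds for finite sums of generating pairs. Any $(u,v)\in\cG\ot B(H_0)$ is a $\sigma$-strong$^*$ limit of such sums $(u_j,v_j)$. For a positive normal functional $\mu$ on $M\ot B(H_0)$, the function $n(w):=\mu((T\ot\id)(ww^*))^{1/2}$ is a $\sigma$-strong$^*$ lower semicontinuous seminorm with values in $[0,\infty]$. Hence
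$$n(u-u_j)\le\liminf_k n(u_k-u_j)=\mu((v-v_j)^*(v-v_j))^{1/2}\longrightarrow0 .$$
So $n(u)^2=\lim n(u_j)^2=\mu(v^*v)$, and it remains to polarize.\qed

\section{Reversible bialgebras and related objects.}

A {\em von Neumann bialgebra} is a pair $(M,\Delta)$, where $\Delta:M\to M\ot M$ is a normal unital $*$-homomorphism with $(\Delta\ot\id)\Delta=(\id\ot\Delta)\Delta$. A {\em left Haar weight} is an n.s.f. weight $\varphi$ on $M$ such that
$$\varphi((\omega\ot\id)\Delta(y))=\omega(1)\varphi(y)\qquad\mbox{for }\omega\in M_*^+,\ y\in M_+,\ \varphi(y)<\infty.$$
Right Haar weights are defined symmetrically. The pair is a {\em locally compact quantum group} if it has both \cite{KV2}.

The {\em product topology} on $M\ot M$ is given by the directed family of seminorms
$$\|X\|_\omega:=(\omega\ot\omega)(X^*X)^{1/2},\qquad\omega\in M_*^+.$$
It is the topology of pointwise convergence on simple tensors of $L\ot L$. Let $\cR_l$ and $\cR_r$ be the closures, in this topology, of the real spans of the pairs
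$$\big(\Delta(x^*)(1\ot y),\,\Delta(y^*)(1\ot x)\big)\qquad\mbox{and}\qquad\big(\Delta(x^*)(y\ot1),\,\Delta(y^*)(x\ot1)\big)$$
respectively, where $x,y\in M$. These are $\sigma$-strongly closed convex sets, so they are $\sigma$-weakly closed.

\begin{defi}{\em
A von Neumann bialgebra is {\em ergodic} (E) if each of the equations $\Delta(x)=x\ot1$ and $\Delta(x)=1\ot x$ has only scalar solutions. It is {\em reversible} (R) if neither $\cR_l$ nor $\cR_r$ contains a pair $(0,Z)$ with $Z\ne0$.}
\end{defi}

\begin{tw}\label{main}
A von Neumann bialgebra is a locally compact quantum group if and only if it is ergodic and reversible.
\end{tw}

\begin{re}{\em
Neither condition can be omitted. The bialgebra $\ell^\infty(\mathbb N)$ is ergodic and not reversible. The comultiplication $\Delta(x)=1\ot x$ on $\mathbb C^2$ is reversible and not ergodic. To verify (R) it suffices to find one faithful normal state $\omega$ for which both maps are closable in the norm $\|\cdot\|_\omega$.}
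\end{re}

\begin{center}{\em Until the end of section 6, $(M,\Delta)$ is ergodic and reversible.}\end{center}
Then $\Delta$ is injective, because $\Delta(x^*)=0$ gives $(0,1\ot x)\in\cR_l$. The assumptions do not change when $\Delta$ is replaced by the opposite comultiplication, so every statement has a mirror image. By slicing, (E) implies that an element $X$ of $B(H)\ot M$ or $H\ot M$ with $(\id\ot\Delta)(X)=X\ot1$ has a trivial second leg. Condition (R) improves this for projections.

\begin{lem}\label{ideal}
If a projection $q\in B(H)\ot M$ satisfies $(\id\ot\Delta)(q)\le q\ot1$, then $q\in B(H)\ot1$.
\end{lem}
\pf For $X,Y\in B(H)\ot M$ and hermitian $\omega\in B(H)_*$, the map $\omega\ot\id\ot\id$ sends the pair
$$\big((\id\ot\Delta)(X^*)(Y\ot1),\ (\id\ot\Delta)(Y^*)(X\ot1)\big)$$
into $\cR_r$. This is clear for simple tensors, and follows in general by separate continuity. For $X=q$, $Y=1-q$ the first entry is zero. By (R) so is the second, which means $q\ot1\le(\id\ot\Delta)(q)$. Now use (E).\qed

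\head{Relations defined by vectors.}

Let $M_l$ and $M_r$ be the von Neumann algebras generated by all $(\id\ot\omega)\Delta(x)$ and by all $(\omega\ot\id)\Delta(x)$, respectively. Then $\Delta(M)\subset M_l\ot M_r$, and coassociativity gives $\Delta(M_l)\subset M_l\ot M_l$. (In the end $M_l=M_r=M$, but we do not know this yet.) For representations $\pi$ of $M_l$ on $H$ and $\pi_r$ of $M_r$ on $H_r$ we put
$$\alpha:=(\pi\ot\id)\Delta,\qquad\beta:=(\id\ot\pi_r)\Delta,\qquad\ha:=\alpha\ot\id,\qquad\hb:=\id\ot\beta .$$
Coassociativity reads $\hb\alpha=\ha\beta$. For a subset $\Xi\subset H$, let $\cG(\pi,\Xi)$ be the $\sigma$-weakly closed real span of the pairs
$$\big(\alpha(x^*)(\xi\ot y),\ \alpha(y^*)(\xi\ot x)\big),\qquad\xi\in\Xi,\ x,y\in M.$$
This is an $\alpha$-relation.

\begin{lem}\label{equiv}
Let $\cG=\cG(\pi,\Xi)$ have domain $\cD$ and null part $\cN$.
\begin{enumerate}
\item $\hb$ maps $\cG$ into $\cG\ot B(H_r)$.
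\item $\cG$ is invariant under $\id\ot\Phi_\omega$, where $\Phi_\omega:=(\id\ot\omega)\Delta$ and $\omega\in M_*^+$.
\item Both $\cN$ and the $\sigma$-weak closure of $\cD$ have the form $(q\ot1)\cE$, with a projection $q\in\pi(M_l)'$.
\end{enumerate}
\end{lem}
\pf 1. The image of a generating pair is $(\ha(X^*)(\xi\ot Y),\ha(Y^*)(\xi\ot X))$, where $X=\beta(x)$ and $Y=\beta(y)$. It lies in $\cG\ot B(H_r)$, since this $\ha$-relation contains $(\xi\ot1\ot1,\xi\ot1\ot1)$.

2. Take $\pi_r$ faithful in 1. and slice the last leg.

3. Each of the two spaces is a $\sigma$-weakly closed $\alpha(M)$-$M$-bimodule. So it equals $P\cE$ for a projection $P\in\cB$ commuting with $\alpha(M)$. By 2. we have $(1-P)(\id\ot\Phi_\omega)(P)=0$ for all $\omega$, that is, $(\id\ot\Delta)(P)\le P\ot1$. By Lemma \ref{ideal}, $P=q\ot1$. Since $P$ commutes with $\alpha(M)$, we get $q\in\pi(M_l)'$.\qed

\begin{prop}\label{exist}
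There are a faithful representation $\pi$ of $M_l$ on a space $H$ and a set $\Xi\subset H$, separating for $\pi(M_l)$, such that $\cG(\pi,\Xi)$ is an involution.
\end{prop}
\pf Let $0\ne a\in M_l$. Since $(0,a\ot1)\notin\cR_l$, there are $\omega\in M_*^+$ and $\epsilon>0$ such that
$$\|X\|_\omega+\|Y-a\ot1\|_\omega\ge\epsilon\qquad\mbox{for all }(X,Y)\in\cR_l .$$
Let $(\pi_0,H_0,\xi_0)$ be the GNS triple of $\omega|_{M_l}$ and $\cG_0:=\cG(\pi_0,\{\xi_0\})$. For $X\in M_l\ot M$ put $u_X:=(\pi_0\ot\id)(X)(\xi_0\ot1)$. Then $\omega(u_X^*u_X)=\|X\|_\omega^2$, and $X\mapsto u_X$ takes the span defining $\cR_l$ onto a $\sigma$-strongly dense subspace of $\cG_0$. So $\pi_0(a)\xi_0\ot1$ is not in the null part $\cN_0=(q\ot1)(H_0\ot M)$ of $\cG_0$.

Let $\pi_a$ be the restriction of $\pi_0$ to $H_a:=(1-q)H_0$, and $\xi_a:=(1-q)\xi_0$. This vector is cyclic and $\pi_a(a)\xi_a\ne0$. Since $\cN_0\oplus\cN_0\subset\cG_0$, we have $\cG(\pi_a,\{\xi_a\})\subset\cG_0$. So the null part of $\cG(\pi_a,\{\xi_a\})$ lies in $\cN_0\cap(H_a\ot M)=0$.

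Now let $\pi:=\bigoplus_a\pi_a$, and let $\Xi$ be the set of all $\xi_a$. Then $\pi$ is faithful and $\Xi$ is separating. The projection onto $H_a$ maps $\cG(\pi,\Xi)$ into $\cG(\pi_a,\{\xi_a\})$, so the null part of $\cG(\pi,\Xi)$ is zero. The closure of its domain is $(p\ot1)\cE$, where $p\in\pi(M_l)'$ fixes every $\xi_a$. Hence $p=1$.\qed

We fix such $\pi,H,\Xi$. From now on $\alpha,\cG,\cD,T,E_t,\kappa_t$ are the corresponding objects of Proposition \ref{ovw}. The mirror construction gives a faithful representation $\pi_r$ of $M_r$ on $H_r$, the map $\beta$, an involution with domain $\cD^r\subset M\ot H_r$, and an operator valued weight $T^r$ over $\beta$. Its cocycle is $E^r_t\in M\ot B(H_r)$, and $\kappa^r_t$ are the associated maps of $\cD^r$.

\section{Commutation of left and right operator valued weights.}

The whole of this section is the proof of the following result.

\begin{tw}\label{comm}
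$T(\id\ot T^r)=T^r(T\ot\id)$ on $B(H)\ot M\ot B(H_r)$. Consequently
\begin{equation}\label{mixed}
\hb(E_t)\,(1\ot E^r_t)=\ha(E^r_t)\,(E_t\ot1).
\end{equation}
\end{tw}
\pf Both $T_1:=T(\id\ot T^r)$ and $T_2:=T^r(T\ot\id)$ are operator valued weights over $\delta:=\hb\alpha=\ha\beta$. By (\ref{chain}) their cocycles are the two sides of (\ref{mixed}).

By Lemma \ref{equiv} and Proposition \ref{ovw} c), for $u_1,u_2\in\cD$ and $b\in M\ot B(H_r)$,
\begin{equation}\label{eq}
(T\ot\id)\big(\hb(u_1)\,b\,\hb(u_2)^*\big)=\hb(u_1^\sharp)^*\,\ha(b)\,\hb(u_2^\sharp).
\end{equation}
The mirror formula with $b=1$ gives, for $v_1,v_2\in\cD^r$,
\begin{equation}\label{eqr}
(\id\ot T^r)(\ha(v_1v_2^*))=\alpha(T^r(v_1v_2^*)).
\end{equation}
Let $\mathcal F\subset H\ot M\ot H_r$ be the space of finite sums $z=\sum_j\hb(u_j)v_j$ with $u_j\in\cD$, $v_j\in\cD^r$. For such $z$, the bimodule property of $\id\ot T^r$ and Proposition \ref{ovw} a) give
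$$T_1(zz^*)=\sum_{j,k}T\big(u_j\,T^r(v_jv_k^*)\,u_k^*\big)=\sum_{j,k}(u_j^\sharp)^*\,\alpha(T^r(v_jv_k^*))\,u_k^\sharp .$$
On the other hand, (\ref{eq}) and the same bimodule property give
$$T_2(zz^*)=\sum_{j,k}T^r\big(\hb(u_j^\sharp)^*\,\ha(v_jv_k^*)\,\hb(u_k^\sharp)\big)=\sum_{j,k}(u_j^\sharp)^*\,(\id\ot T^r)(\ha(v_jv_k^*))\,u_k^\sharp .$$
By (\ref{eqr}) the two results are the same bounded operator.

Let $\nabla_j$ be the spatial derivative of $\theta T_j$. Let $V$ be the span of the vectors $\delta(x^*)z\Lambda(y)$ with $z\in\mathcal F$ and $x,y\in\cT$. It is dense in $H\ot L\ot H_r$, because $\cD$ and $\cD^r$ are $\sigma$-weakly dense. Since $\mathcal F$ is a $\delta(M)$-$M$-bimodule, the computation above and (\ref{spatial}) show that
$$\|\nabla_1^{1/2}\zeta\|=\|\nabla_2^{1/2}\zeta\|<\infty\qquad(\zeta\in V).$$
Next, the mirror image of (\ref{cov}) gives
$$\nabla_1^{it}\,\hb(u)v\,\nabla^{-it}=\hb(E_t)(1\ot E_t^r)\,(\id\ot\sigma_t\ot\id)(\hb(u)v)=\hb(\kappa_t(u))\,\kappa^r_t(v).$$
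By Proposition \ref{ovw} b) it follows that $V$ is invariant under $\nabla_1^{it}$. A dense subspace of $\Dom\nabla_1^{1/2}$ with this property is a core for $\nabla_1^{1/2}$. So $\nabla_2\le\nabla_1$ by (F).

The mirror argument interchanges $T_1$ and $T_2$ and gives $\nabla_1\le\nabla_2$. Therefore $\theta T_1=\theta T_2$, and so $T_1=T_2$.\qed

\section{Radon--Nikodym cocycles.}

So far the first leg of $E_t$ is only known to lie in $B(H)$. In this section we factor it into a part belonging to $\pi(M_l)$ and a one parameter group $Q^{it}$. We also show that the first part satisfies a cocycle identity with respect to $\Delta$. The tool is the following consequence of (\ref{mixed}).

\begin{lem}\label{norm}
Let $\tilde\pi$ be a faithful representation of $M_l$ on $\tilde H$, and $\tilde\alpha:=(\tilde\pi\ot\id)\Delta$. Let $\tilde T$ be an operator valued weight over $\tilde\alpha$ whose cocycle satisfies
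\begin{equation}\label{mixed2}
(\id\ot\beta)(\tilde E_t)(1\ot E_t^r)=(\tilde\alpha\ot\id)(E_t^r)(\tilde E_t\ot1).
\end{equation}
\begin{enumerate}
\item The modular group of $\theta\tilde T$ preserves $\tilde\pi(M_l)'\ot1$.
\item If moreover $\tilde T(k\ot1)=\Tr_{\tilde Q}(k)1$ for all $k\in B(\tilde H)_+$, where $\tilde Q$ is positive, non-singular and self-adjoint, then $\tilde E_t(\tilde Q^{-it}\ot1)\in\tilde\pi(M_l)\ot M$.
\end{enumerate}
\end{lem}
\pf 1. Put $\chi:=\theta\tilde T$. For $c\in\tilde\pi(M_l)'$ let $z:=\sigma_t^\chi(c\ot1)=\tilde E_t(c\ot1)\tilde E_t^*$. Since $\sigma^\chi$ preserves $\tilde\alpha(M)$, the element $z$ commutes with $\tilde\alpha(M)$. Conjugating $c\ot1\ot1$ by the two sides of (\ref{mixed2}) we obtain $(\id\ot\beta)(z)=z\ot1$. By (E), $z=\gamma_t(c)\ot1$ for some operator $\gamma_t(c)$, and this operator commutes with $\tilde\pi(M_l)$.

2. Fix $0\ne x\in\cT$. For $k\ge0$ we have $\chi(\tilde\alpha(x^*)(k\ot1)\tilde\alpha(x))=\theta(x^*x)\Tr_{\tilde Q}(k)$. Let $c$ be entire for $\gamma$. We apply (\ref{kms}) to $c\ot1$, which commutes with $\tilde\alpha(M)$. The inequality shows that entire elements preserve $\Dom\tilde Q^{1/2}$. The equality, with $k=|\eta)(\zeta|$, gives
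$$(\tilde Q^{1/2}\zeta\,|\,\tilde Q^{1/2}c\eta)=(\tilde Q^{1/2}\gamma_{-i}(c)^*\zeta\,|\,\tilde Q^{1/2}\eta),\qquad\eta,\zeta\in\Dom\tilde Q^{1/2}.$$
So $\gamma_{-i}(c)\tilde Q\subset\tilde Qc$, and $\gamma_t=\Ad\tilde Q^{it}$ by Lemma \ref{gen}. Therefore $\tilde E_t(\tilde Q^{-it}\ot1)$ commutes with $\tilde\pi(M_l)'\ot1$.\qed

\head{The operators $K$ and $Q$.}

\begin{lem}\label{K}
There is a closed, densely defined, antilinear operator $K=K^{-1}$ on $H$ with $\Dom K=\{\eta:\eta\ot1\in\cD\}$ and $(\eta\ot1)^\sharp=K\eta\ot1$. For $\eta\in\Dom K$ and $y\in M_+$,
\begin{equation}\label{TK}
T(p_\eta\ot y)=(\omega_{K\eta}\ot\id)\alpha(y).
\end{equation}
\end{lem}
\pf Let $\eta\ot1\in\cD$. By Lemma \ref{equiv} and since $\cN=0$, the element $(\eta\ot1)^\sharp$ is fixed by $\id\ot\Phi_\omega$ for every normal state $\omega$. By (E) it has the form $K\eta\ot1$. Clearly $K$ is a closed antilinear involution. Formula (\ref{TK}) is Proposition \ref{ovw} a) for $u=\eta\ot y^{1/2}$, since $u^\sharp=\alpha(y^{1/2})(K\eta\ot1)$.

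It remains to prove density. By (\ref{mixed}) and Lemma \ref{norm}, the modular group of $\theta T$ induces a one parameter group on $\pi(M_l)'$. Let $c$ be entire for it and let $\xi\in\Xi$. Since $K\xi=\xi$, we have $T(p_\xi\ot1)=\|\xi\|^21$. By (\ref{kms}) there is a constant $C$ with
$$\theta(x^*T(p_{c\xi}\ot1)x)\le C\,\theta(x^*T(p_\xi\ot1)x)=C\|\xi\|^2\|\Lambda(x)\|^2\qquad(x\in\cT).$$
So $T(p_{c\xi}\ot1)$ is bounded, and $c\xi\in\Dom K$ by Proposition \ref{ovw} a). These vectors are total, because $\Xi$ is separating for $\pi(M_l)$.\qed

We put $Q:=K^*K$. The mirror objects on $H_r$ are $K_r$ and $Q_r$.

\begin{prop}\label{scalar}
For every Hilbert space $H_0$ and every $k\in B(H_0\ot H)_+$,
$$(\id\ot T)(k\ot1)=(\id\ot\Tr_Q)(k)\ot1 .$$
\end{prop}
\pf In this proof the identity map of $B(H_0)$ is omitted from the notation. Put $m:=T(k\ot1)$, an element of the extended positive part of $B(H_0)\ot M$. We show that $\beta(m)=m\ot1$.

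First we claim that for $Z\in(B(H_0)\ot\cB)_+$ with $T(Z)$ bounded,
\begin{equation}\label{bdd}
(T\ot\id)(\hb(Z))=\beta(T(Z)).
\end{equation}
Let $H_0=\mathbb C$. Then $Z=\sum u_ju_j^*$, where $u_j:=Z^{1/2}(\eta_j\ot1)$ for an orthonormal basis $(\eta_j)$ of $H$. Each $u_j$ is in $\cD$ by Proposition \ref{ovw} a). So (\ref{bdd}) follows from (\ref{eq}) with $b=1$ and normality. For general $H_0$ it follows that the two sides of (\ref{bdd}) have the same slices by $B(H_0)_*^+$. The right side is bounded, so they are equal by (F).

Let $e_n$ be the spectral projection of $m$ for $[0,n]$. For $Z=\alpha(e_n)(k\ot1)\alpha(e_n)$ formula (\ref{bdd}) reads
$$\beta(e_n)(m\ot1)\beta(e_n)=\beta(me_n).$$
If the form $\beta(m)$ is finite at a vector $\zeta$, then $\beta(e_n)\zeta\to\zeta$. So lower semicontinuity of $m\ot1$ gives $m\ot1\le\beta(m)$.

For the opposite inequality we evaluate both sides of Theorem \ref{comm} on $k\ot1\ot p_\zeta$, where $\zeta\in\Dom K_r$. The mirror image of (\ref{TK}) is $T^r(y\ot p_\zeta)=(\id\ot\omega_{K_r\zeta})\beta(y)$. It extends to positive $y\in B(H_0)\ot M$ by slicing and (F), and then to $y=m$ by normality. We obtain
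$$\|K_r\zeta\|^2\,m=T^r(m\ot p_\zeta)=(\id\ot\omega_{K_r\zeta})\beta(m).$$
So $\beta(m)$ and $m\ot1$ agree on the algebraic tensor product of the form domain of $m$ with $\Dom K_r$. This is a form core for $m\ot1$, hence $\beta(m)\le m\ot1$ by (F).

Thus $\beta(e_n)=e_n\ot1$, and the same holds for all spectral projections of $m$. By (E), $m=m_0\ot1$ for some $m_0$ in the extended positive part of $B(H_0)$. If $H_0=\mathbb C$ and $k=p_\eta$, then $m_0\in[0,\infty]$. By Proposition \ref{ovw} a) it is finite exactly when $\eta\in\Dom K$, and then it equals $\|K\eta\|^2$. So $m_0=\Tr_Q(p_\eta)$. Normality gives the result for $H_0=\mathbb C$ and all $k$. In general $m_0$ is determined by its values on $B(H_0)_*^+$, and slicing reduces their computation to that case.\qed

\head{The cocycle identity.}

\begin{prop}\label{cocycle}
There are strongly continuous families of unitaries $D_t\in M_l\ot M$ and $D_t^r\in M\ot M_r$ such that
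$$E_t=(\pi\ot\id)(D_t)(Q^{it}\ot1),\qquad E^r_t=(\id\ot\pi_r)(D^r_t)(1\ot Q_r^{it}).$$
They satisfy
\begin{align}
(\Delta\ot\id)(D_t)&=(\id\ot\Delta)(D_t)\,(1\ot D_t),\label{ll}\\
(\Delta\ot\id)(D^r_t)\,(D_t\ot1)&=(\id\ot\Delta)(D_t)\,(1\ot D^r_t).\label{lr}
\end{align}
\end{prop}
\pf Let $\pi_2:=(\pi\ot\pi)\Delta|_{M_l}$ and $\alpha_2:=(\pi_2\ot\id)\Delta=(\id\ot\alpha)\alpha$. Then $T^{(2)}:=T(\id\ot T)$ is an operator valued weight over $\alpha_2$. By (\ref{chain}) its cocycle is
\begin{equation}\label{E2}
E^{(2)}_t=(\id\ot\alpha)(E_t)(1\ot E_t).
\end{equation}
It satisfies (\ref{mixed2}). Indeed, omitting $t$ and using (\ref{mixed}) twice, on $H\ot H\ot L\ot H_r$ we have
\begin{align*}
(\id\ot\id\ot\beta)(E^{(2)})\,E^r_{34}
&=(\id\ot\ha\beta)(E)\,\big(1\ot\ha(E^r)\big)\,E_{23}\\
&=(\id\ot\ha)\big(\hb(E)(1\ot E^r)\big)\,E_{23}
=(\alpha_2\ot\id)(E^r)\,(E^{(2)}\ot1).
\end{align*}
Two applications of Proposition \ref{scalar} give $T^{(2)}(k\ot1)=\Tr_{Q\ot Q}(k)1$.

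Now let $\tilde\pi:=\pi\oplus\pi_2$. For a positive $2\times2$ block matrix $b$ put $\tilde T(b):=T(b_{11})+T^{(2)}(b_{22})$. The weight $\theta\tilde T$ is a balanced weight, so $\tilde E_t=E_t\oplus E_t^{(2)}$. All assumptions of Lemma \ref{norm} hold with $\tilde Q:=Q\oplus(Q\ot Q)$. Hence there is one unitary $D_t\in M_l\ot M$ for which both
$$E_t=(\pi\ot\id)(D_t)(Q^{it}\ot1)\qquad\mbox{and}\qquad E^{(2)}_t=(\pi_2\ot\id)(D_t)(Q^{it}\ot Q^{it}\ot1).$$
The first equality shows continuity. Substituting both in (\ref{E2}) and using faithfulness of $\pi$, we get (\ref{ll}). The family $D^r_t$ comes from the mirror argument. Substituting the formulae for $E_t$ and $E^r_t$ in (\ref{mixed}), and cancelling $Q^{it}\ot1\ot Q_r^{it}$ on the right, we get (\ref{lr}).\qed

\section{Haar measure.}

We now show that $D_t$ is a coboundary, and use this to correct the arbitrary weight $\theta$ to an invariant one. Put
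$$V_t:=\{v\in M:\ \Delta(v)D_t=1\ot v\}.$$
With $A:=\nabla_{\theta T}$, Proposition \ref{cocycle} and (\ref{spatial}) show that
\begin{equation}\label{V}
v\in V_t\iff\alpha(v)A^{it}=Q^{it}\ot v\nabla^{it}.
\end{equation}

\begin{lem}\label{cob}
There is a strongly continuous family of unitaries $v_t\in V_t$ with $v_{t+s}=v_t\sigma_t(v_s)$.
\end{lem}
\pf Let $w_t:=D_t^*D_t^r\in M\ot M$. By (\ref{ll}) and (\ref{lr}),
$$(\Delta\ot\id)(w_t)(D_t\ot1)=(1\ot D_t^*)\,(\id\ot\Delta)(D_t^*D_t)\,(1\ot D_t^r)=1\ot w_t.$$
So all slices $(\id\ot\omega)(w_t)$ belong to $V_t$. In particular $V_t\ne0$.

From (\ref{V}) and $A^{it}\alpha(x)A^{-it}=\alpha(\sigma_t(x))$ we get
$$V_t\,\sigma_t(V_s)\subset V_{t+s},\qquad\sigma_{-t}(V_t^*)\subset V_{-t}.$$
Moreover $V_0=\mathbb C1$ by (E). Hence $V_tV_t^*$ and $V_t^*V_t$ consist of scalars. So $V_t$ is spanned by a single unitary $u_t$, and $w_t=u_t\ot r_t$ for some unitary $r_t$.

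The automorphisms $g_t:=\Ad(u_t\nabla^{it})$ of $B(L)$ form a one parameter group. It is $\sigma$-weakly continuous, because $g_t(z)\ot1=w_t(\nabla^{it}z\nabla^{-it}\ot1)w_t^*$. Every such group is implemented by a strongly continuous unitary group $U_t$ \cite[Example 3.2.35]{BR}. Then $v_t:=U_t\nabla^{-it}$ is a scalar multiple of $u_t$ and has the required properties.\qed

Let $\varphi$ be the n.s.f. weight on $M$ with $[\varphi:\theta]_t=v_t$.

\begin{prop}\label{haar}
$\varphi$ is a left Haar weight.
\end{prop}
\pf By (\ref{V}),
$$[\varphi T:\Tr\ot\theta]_t=\alpha(v_t)E_t=Q^{it}\ot v_t=[\Tr_Q\ot\varphi:\Tr\ot\theta]_t.$$
Therefore $\varphi T=\Tr_Q\ot\varphi$. Let $y\in M_+$ with $\varphi(y)<\infty$, and let $\eta\in\Dom K$. We evaluate both weights on $p_\eta\ot y$ and use (\ref{TK}):
$$\varphi\big((\omega_{K\eta}\ot\id)\alpha(y)\big)=\|K\eta\|^2\varphi(y).$$
The range of $K$ is dense, so $(\id\ot\varphi)\alpha(y)=\varphi(y)1$ by (F). Since $\pi$ is faithful, the restriction to $M_l$ of any $\omega\in M_*^+$ has the form $\omega_1\circ\pi$ with $\omega_1\in B(H)_*^+$. Hence $\varphi((\omega\ot\id)\Delta(y))=\omega(1)\varphi(y)$.\qed

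\section{Necessity and summary.}

The mirror image of Proposition \ref{haar} gives a right Haar weight. So one implication of Theorem \ref{main} is proved. For the other we use the following observation, in which $\bar\omega(z):=\overline{\omega(z^*)}$.

\begin{lem}\label{impl}
Let $(M,\Delta)$ be a von Neumann bialgebra with $M\subset B(H)$, and let $U$ be a unitary on $H\ot H$ with $\Delta(x)=U(x\ot1)U^*$. Put $a_\omega:=(\omega\ot\id)(U)$ for $\omega\in B(H)_*$. If the map $a_\omega\mapsto a_{\bar\omega}$ is well defined and $\sigma$-weakly closable, then $\cR_r$ contains no pair $(0,Z)$ with $Z\ne0$.
\end{lem}
\pf For $\eta,\zeta\in H$ the map $s_{\eta,\zeta}(X):=(\omega_{\eta,\zeta}\ot\id)(U^*X)$ is continuous from the product topology to the $\sigma$-strong topology. Let $X=\sum\Delta(x_j^*)(y_j\ot1)$, $Y=\sum\Delta(y_j^*)(x_j\ot1)$ and $\omega:=\sum\omega_{y_j\zeta,\,x_j\eta}$. Then
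$$s_{\eta,\zeta}(X)=a_\omega^*,\qquad s_{\zeta,\eta}(Y)=a_{\bar\omega}^*.$$
So $(0,Z)\in\cR_r$ implies $s_{\zeta,\eta}(Z)=0$ for all $\eta,\zeta$, that is, $Z=0$.\qed

Let $(M,\Delta)$ be a locally compact quantum group. By \cite{KV1,KV2} (see also \cite{VD3}) it is ergodic. Its right regular representation $U$ implements $\Delta$ as in the lemma, and its antipode is a $\sigma$-weakly closed map sending $a_\omega$ to $a_{\bar\omega}^*$. So the lemma applies. It applies also to the opposite quantum group, and this takes care of $\cR_l$. The proof of Theorem \ref{main} is complete.\qed

Let us collect what an ergodic, reversible von Neumann bialgebra turns out to possess.
\begin{itemize}
\item There are commuting operator valued weights $T$ and $T^r$ attached to left and right translations.
\item Every n.s.f. weight $\theta$ on $M$ has a Radon--Nikodym cocycle, and $D_t=\Delta(v_t^*)(1\ot v_t)$.
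\item The equation $[\varphi:\theta]_t=v_t$ defines a left Haar weight, and there is a right one.
\item Consequently the whole theory of \cite{KV1,KV2} is available: the density conditions, the antipode and its polar decomposition, a manageable multiplicative unitary, the $C^*$-algebra and the dual.
\end{itemize}
So (E) and (R) may serve as the definition of a locally compact quantum group. We do not know whether the product topology in (R) can be replaced by the $\sigma$-weak one.

\section{Appendixes}

{\large\bf A. Measurable semigroups.}
Let $(G,\mu)$ be a standard probability space with a Borel multiplication, associative almost everywhere, such that $\mu*\mu$ is equivalent to $\mu$. Then $M=L^\infty(G,\mu)$ is a bialgebra with $\Delta(x)(g,h)=x(gh)$. Let $\nu_l$ and $\nu_r$ be the images of $\mu\times\mu$ under $(g,h)\mapsto(gh,h)$ and $(g,h)\mapsto(gh,g)$.

\begin{prop}
$L^\infty(G,\mu)$ is reversible iff each of the measures $\nu_l,\nu_r$ is equivalent to its image under the flip of $G\times G$.
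\end{prop}
\pf The span defining $\cR_l$ consists of the pairs $(f(gh,h),\overline{f(h,gh)})$, where $f$ is a finite sum of products of bounded Borel functions of one variable. Let $\check\nu_l$ be the flipped measure. If it is equivalent to $\nu_l$, we get closability in $L^2(\mu\times\mu)$ by passing to almost everywhere convergent subsequences. Otherwise there is a Borel set $N$ with $\nu_l(N)=0<\check\nu_l(N)$. Approximating its indicator function in $L^2(\nu_l+\check\nu_l)$ by a uniformly bounded sequence of such $f$, we find a pair $(0,Z)\in\cR_l$ with $Z\ne0$. The case of $\cR_r$ is the same.\qed

So (R) says that the left and right random walks are reversible up to a change of density. If $G$ is a Borel group and $\mu$ is left quasi-invariant, then by Fubini's theorem $\mu$ is also right quasi-invariant, and $\nu_l,\nu_r$ are equivalent to $\mu\times\mu$. Both conditions hold, and we recover Mackey's invariant measure.

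The existence of an antipode would not be enough in Theorem \ref{main}. Take $G=\mathbb R$, with $\mu$ equivalent to the sum of the Lebesgue measure and the point mass at $0$. This bialgebra is ergodic, and $x(g)\mapsto x(-g)$ is a bounded antipode. But a step away from $0$ is almost surely not undone, so (R) fails, and there is no faithful invariant weight.

\medskip\noindent
{\large\bf B. Multiplicative unitaries.}
To show how the conditions can be checked in a non-commutative situation, let $W$ be a unitary on $H\ot H$ with $W_{23}W_{12}=W_{12}W_{13}W_{23}$. We assume neither regularity nor manageability. Put $a_\omega:=(\omega\ot\id)(W)$ and $b_\omega:=(\id\ot\omega)(W)$, and let $M$ and $\hat M$ be the von Neumann algebras generated by these two families. Then $W\in\hat M\ot M$, and $\Delta(x):=W(x\ot1)W^*$ is a comultiplication on $M$ with $(\id\ot\Delta)(W)=W_{12}W_{13}$.

\begin{prop}
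If the maps $a_\omega\mapsto a_{\bar\omega}$ and $b_\omega\mapsto b_{\bar\omega}$ are well defined and $\sigma$-weakly closable, then $(M,\Delta)$ is a locally compact quantum group.
\end{prop}
\pf By the pentagon equation both families are algebras and both maps are multiplicative. Let $\mathcal A$ be the $\sigma$-weak closure of $\{a_\omega:\omega=\bar\omega\}$. Closability gives $\mathcal A\cap i\mathcal A=0$. So the functionals $\mu\in M_*$ which are real on $\mathcal A$ separate the points of $M$. For these $\mu$ the operator $b_\mu$ is self-adjoint. Hence the norm closure of $\{b_\omega\}$ is a $C^*$-algebra. It is non-degenerate, so $\{b_\omega\}$ is $\sigma$-weakly dense in $\hat M$. In the same way $\{a_\omega\}$ is dense in $M$.

By polar decomposition, each such $\mu$ equals $\omega_{\eta,\xi}$ in a representation in which $\eta$ and $\xi$ are cyclic. Since $\mu(a_{\bar\omega})=\overline{\mu(a_\omega)}$, the densely defined maps $a_\omega\xi\mapsto a_{\bar\omega}\xi$ and $a_\omega^*\eta\mapsto a_{\bar\omega}^*\eta$ are formal adjoints, hence closable. Taking a direct sum we get a faithful representation of $M$ and a closed, densely defined, antilinear involution $S$ with $a_{\bar\omega}S\subset Sa_\omega$. Likewise we get a faithful representation of $\hat M$ and $\hat S$ with $b_{\bar\omega}\hat S\subset\hat Sb_\omega$.

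Let $W$ act in the tensor product of these representations. For vectors in the appropriate domains, the two inclusions give in turn
$$(\xi\ot q\,|\,W(\hat S^*\eta\ot Sp))=\overline{(\hat S^*\eta\ot S^*q\,|\,W(\xi\ot p))}=(\eta\ot p\,|\,W(\hat S\xi\ot S^*q)).$$
So $WX\subset XW^*$ for $X:=\hat S^*\ot S$. Since $X=X^{-1}$, taking inverses gives $WX=XW^*$. Let $S=IP$ and $\hat S^*=\hat I\hat P$ be polar decompositions. By their uniqueness, $W$ commutes with $\hat P^{it}\ot P^{it}$, and $(\hat I\ot I)W(\hat I\ot I)=W^*$. (This use of polar decomposition is as in \cite{KV1,VD3}.) It follows that $\tau_t:=\Ad P^{it}$ and $j:=\Ad I$ preserve $M$. From $(\id\ot\Delta)(W)=W_{12}W_{13}$ we get
$$\Delta\tau_t=(\tau_t\ot\tau_t)\Delta,\qquad\Delta j=(j\ot j)\Delta^{\rm op}.$$
The antilinear automorphism $j$ interchanges the two halves of (R) and the two halves of (E). So (R) follows from Lemma \ref{impl}.

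For (E), note that the algebra $\{x:\Delta(x)=1\ot x\}$ is $\tau$-invariant. So it is enough to show that its entire elements are scalars. For such $x$ we have $yS\subset Sx$ with $y:=j(\tau_{-i}(x))$. On the original space $W(x\ot1)=(1\ot x)W$, that is, $xa_\omega=a_{\omega(\cdot\,x)}$. Moving this element through $S$ in two ways we get $ya_{\bar\omega}=a_{\bar\omega(x^*\cdot)}$. This means $(1\ot y)W=(x^*\ot1)W$, so $x$ is a scalar. Now Theorem \ref{main} applies.\qed

\end{document}
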